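\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\eps}{\varepsilon}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}\ }

\begin{document}

\begin{center}
{\large\bf Moments of complex powers of the Riemann zeta function\\ on the critical line}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small\noindent{\bf Abstract.} We prove, without any hypothesis, that the mean square of $\zeta(\frac12+it)^k$ on $[T,2T]$ has order $(\log T)^{|k|^2}$ for every complex $k$ with $\Re k\ge0$ and $|k|<\sqrt2$. In particular the mean of $e^{2\pi bS(t)}$ has order $(\log T)^{b^2}$ for real $|b|<\sqrt2$. The method also shows that the proportion of zeros of multiplicity at least $m$ is $O(e^{-cm})$ for every $c<\sqrt2\,\pi$.}

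\medskip\noindent{\bf Mathematics Subject Classification.} 11M06, 11M26

\noindent{\bf Keywords.} Riemann zeta function, moments, argument, mollifier, multiple zeros

\section{Introduction}

Write $s=\sigma+it$. The Riemann zeta function satisfies $\zeta(s)=\chi(s)\zeta(1-s)$, where $\chi(s)=\pi^{s-1/2}\Gamma(\frac{1-s}2)/\Gamma(\frac s2)$. If $t$ is not the ordinate of a zero, we define $\log\zeta(\sigma+it)$ by continuation along the horizontal line from $\sigma=+\infty$, and put $S(t)=\frac1\pi\Im\log\zeta(\frac12+it)$. The number of zeros with ordinate in $(0,t]$, counted with multiplicity, is then (see [21])
\begin{equation}\label{N}
N(t)=\frac t{2\pi}\log\frac t{2\pi e}+\frac78+S(t)+O(1/t).
\end{equation}
For complex $k$ let $\zeta(s)^k=\exp(k\log\zeta(s))$. If $k=a-ib$ with $a,b$ real, the moment studied here is
$$
I_k(T)=\int_T^{2T}|\zeta(\tfrac12+it)^k|^2dt=\int_T^{2T}|\zeta(\tfrac12+it)|^{2a}e^{2\pi bS(t)}dt .
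$$
The random matrix model of Keating and Snaith [14] predicts that for $\Re k\ge0$
\begin{equation}\label{conj}
I_k(T)\asymp T(\log T)^{|k|^2}.
\end{equation}

For real $k$ much is known. The cases $k=1,2$ are classical. In 1981, Heath-Brown [10] proved \eqref{conj} for $k=1/n$, and the upper bound for $k=1+1/n$ was obtained by Bettin, Chandee and Radziwi\l\l\ [3]. The lower bound holds for every $k\ge0$, by Radziwi\l\l\ and Soundararajan [18] and Heap and Soundararajan [9]. On the Riemann Hypothesis, Soundararajan [20] and Harper [7] established the upper bound for every $k\ge0$, the first with an extra factor $(\log T)^\eps$. In 2019, Heap, Radziwi\l\l\ and Soundararajan [8] proved it unconditionally for $0\le k\le2$.

For the argument, Selberg [19] found in 1946 the asymptotics of the even power moments of $S(t)$. Its exponential moments were studied by Najnudel [17], who showed on the Riemann Hypothesis that
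$$
I_{ib}(T)\ll T(\log T)^{b^2+\eps}.
$$
Inoue [13] improved this conditional bound and treated other complex $k$. He also derived unconditional upper bounds from zero density estimates, in a restricted range of $k$. As far as we know, the order of magnitude of $\int_T^{2T}e^{2\pi S(t)}dt$ has not been determined unconditionally.

Three difficulties arise when $k$ is not real.

a) The function $S(t)$ jumps at the ordinate of every zero, on the critical line or not, and it is not controlled by $|\zeta(\frac12+it)|$. So one cannot interpolate between known moments by H\"older's inequality, as is done in [8].

b) The bulk of $I_k(T)$ should come from a set of measure about $T(\log T)^{-|k|^2}$. Zeros off the critical line must be shown to be rare relative to this thin set.

c) The range of $k$ depends directly on the constant in the inequality that bounds $\log\zeta(\frac12+it)$ in terms of the distance of the nearby zeros from the line.

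Our main result is as follows.

\head{Theorem 1.} {\it Let $0<K<\sqrt2$. For large $T$, uniformly for complex $k$ with $\Re k\ge0$ and $|k|\le K$,
$$
I_k(T)\asymp_K T(\log T)^{|k|^2}.
$$
In particular, $\int_T^{2T}e^{2\pi bS(t)}dt\asymp T(\log T)^{b^2}$ for every real $b$ with $|b|<\sqrt2$.}

\head{Remark.} We do not obtain \eqref{conj} in the whole half-plane. Its truth for all imaginary $k$ would imply $S(t)=o(\log t)$. In section 5 we deduce a Gaussian bound for the tails of $S(t)$, and an exponential bound for the number of zeros of high multiplicity.

\medskip
Like Selberg [19], we move from $\frac12+it$ to a point at a distance of order $A/\log T$ on the right, where $A$ depends on $t$. There we approximate $\zeta^k$ by a partial sum of its Dirichlet series, as in Heath-Brown [10]. Using the square of this sum as a weight, we show that large values of $A$ have frequency about $e^{-4A/3}$ at most. This deals with b). The exponent $\frac43$ is that of Ingham's density theorem [12] near the critical line, and the arithmetic input is the twisted fourth moment, as in [8].

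The main new step deals with a) and c). We prove that the return to the critical line increases $\log|\zeta^k|$ by at most about $\frac{\sqrt2}3|k|A$. The condition $2\cdot\frac{\sqrt2}3|k|<\frac43$ is then the range in Theorem 1. On the Riemann Hypothesis, bounds for $\log\zeta$ are obtained by summing an entire majorant over the zeros (Goldston and Gonek [6], Chandee and Soundararajan [5], Carneiro, Chandee and Milinovich [4]). Our majorant is valid in a whole strip, and is harmonic except for singularities which include two slits along the critical line. The slits allow us to use the fourth moment a second time. Without them the argument gives $\frac12$ in place of $\frac{\sqrt2}3$, and only the range $|k|<\frac43$.

\section{First steps of the proof and some lemmas}

Let $T$ be large, $L=\log T$, $|k|\le2$ and $0<\eps<\frac1{10}$. Lemma 6 below, which is independent of the rest of the paper apart from Lemma 3, provides $R\ge10$ and $\eta>0$ in terms of $\eps$. Fix $\delta>0$ such that
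$$
1/(10\delta)\in\mathbb N,\qquad 10\delta\le\eps,\qquad 4R\delta\le\eta .
$$
Implied constants, and the exponents denoted by $C$, may depend on $\eps$ but not on $k$.

Let $\phi:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. With $\zeta(s)^\kappa=\sum d_\kappa(n)n^{-s}$, put
$$
D_\kappa(s)=\sum_n\frac{d_\kappa(n)}{n^s}\,\phi\Big(\frac{\log n}{\delta L}\Big),\qquad M=D_{-1},\qquad H=D_1D_kD_{-k},
$$
and
\begin{equation}\label{E}
E_1=\zeta M-1,\qquad E_2=MH-1,\qquad E_3=L^{-1}(D_k'M+kD_kM')D_1D_{-k}.
\end{equation}
All three expressions would vanish if each $D_\kappa$ were replaced by $\zeta^\kappa$. Hence their Dirichlet coefficients vanish for $n\le T^\delta$. These coefficients are $O(d_8(n))$. Our weights are
$$
W_B(t)=|D_k(\tfrac12+B/L+it)|^2\qquad(B\ge0).
$$

For $t\in[T,2T]$ and $3\le A\le L+1$ write
$$
s(z)=\tfrac12+it+z/L,\qquad z=x+iy,\qquad s_A=s(2A).
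$$
We call $t$ {\it $A$-good} if for all $|y|\le RA$
\begin{align}
|E_j(s(z))|&\le e^{-\delta^2x} &&(x\ge A,\ j=1,2,3),\label{G1}\\
|\zeta(s(z))M(s(z))|&\le e^{A/3} &&(-1\le x\le A),\label{G2}\\
|M(s(z))H(s_A)|&\le e^{3R\delta A} &&(|x|\le RA).\label{G3}
\end{align}
Let $\mathcal B(A)$ be the set of the remaining $t\in[T,2T]$. We estimate the weighted measure of $\mathcal B(A)$ in section 3, and $\log\zeta$ at good points in section 4.

We use the mean value theorem [16]
\begin{equation}\label{MV}
\int_{X}^{X+Y}\Big|\sum_n c_nn^{-it}\Big|^2dt=\sum_n(Y+O(n))|c_n|^2,
\end{equation}
and the following formula, first proved for shorter polynomials by Hughes and Young [11].

\head{Lemma 1} (Bettin, Bui, Li and Radziwi\l\l\ [2]). {\it Let $F(s)=\sum_{n\le T^{1/5}}f(n)n^{-s}$ with $f(n)\ll_\nu n^\nu$ for every $\nu>0$. Let $\varpi$ be a fixed smooth function of compact support in $(0,\infty)$, and let $\alpha_1,\dots,\alpha_4\ll1/L$ be distinct. Then
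\begin{equation}\label{four}
\int\prod_{j=1}^2\zeta(\tfrac12+\alpha_j+it)\prod_{j=3}^4\zeta(\tfrac12-\alpha_j-it)\,|F(\tfrac12+it)|^2\varpi(t/T)\,dt
\end{equation}
equals $O(T^{24/25})$ plus the sum, over the six choices of a pair $\{\alpha,\beta\}$ among the $\alpha_j$, with complementary pair $\{\alpha',\beta'\}$, of
$$
Z\int\Big(\frac t{2\pi}\Big)^{\alpha+\beta-\alpha_1-\alpha_2}\varpi(t/T)\,dt\ \sum_{m,n}\frac{f(m)\overline{f(n)}}{[m,n]}\,h\Big(\frac m{(m,n)}\Big)h'\Big(\frac n{(m,n)}\Big).
$$
Here
$$
Z=\frac{\zeta(1+\alpha-\alpha')\zeta(1+\alpha-\beta')\zeta(1+\beta-\alpha')\zeta(1+\beta-\beta')}{\zeta(2+\alpha+\beta-\alpha'-\beta')},
$$
and $h$ is the multiplicative function given by
$$
h(p^e)=\frac{\sum_{l\ge0}\tau(p^l)\tau'(p^{l+e})p^{-l}}{\sum_{l\ge0}\tau(p^l)\tau'(p^l)p^{-l}},\quad
\tau(n)=\sum_{uv=n}u^{-\alpha}v^{-\beta},\quad \tau'(n)=\sum_{uv=n}u^{\alpha'}v^{\beta'}.
$$
The function $h'$ is defined in the same way with $\tau$ and $\tau'$ interchanged.}

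\medskip
We say that $F(s)=\sum f(n)n^{-s}$ has {\it type $\kappa$} if
$$
f(n)=\sum_{n_1\cdots n_r=n}d_{\kappa_1}(n_1)\cdots d_{\kappa_r}(n_r)\,\Psi\Big(\frac{\log n_1}L,\dots,\frac{\log n_r}L\Big),
$$
where $|\kappa_j|\le2$, $\kappa_1+\dots+\kappa_r=\kappa$, and $\Psi$ is smooth on $[0,\infty)^r$ and supported in $\xi_1+\dots+\xi_r\le1$. Thus $F$ has length at most $T$. Let $\|F\|$ be the largest of the suprema of $|\Psi|$ and of the moduli of its derivatives of order at most $J$, where $J$ is large in terms of $r$. Below, $r$ is always bounded in terms of $\delta$.

When such polynomials are multiplied, and the supports remain admissible, the types add and the norms are submultiplicative. Replacing $s$ by $s+w/L$ multiplies $\Psi$ by $e^{-w(\xi_1+\dots+\xi_r)}$. In particular
\begin{equation}\label{norm}
\|D_\kappa(\cdot+w/L)\|\ll(1+|w|)^Ce^{2\delta\max(0,-\Re w)}.
\end{equation}

\head{Lemma 2.} {\it {\rm(i)} If $F$ has type $k$, then
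$$\int_{T/4}^{4T}|F(\tfrac12+it)|^2dt\ll\|F\|^2TL^{|k|^2}.$$
{\rm(ii)} If $F$ has type $k-2$ and length at most $T^{1/5}$, then for $|x|\le2$
$$\int_{T/4}^{4T}|\zeta(\tfrac12+x/L+it)|^4|F(\tfrac12+it)|^2dt\ll\|F\|^2TL^{|k|^2}.$$}

\head{Proof.} Let $\|F\|=1$. Extend $\Psi$ to a function of bounded support and bounded $C^J$ norm on $\mathbb R^r$. Fourier inversion gives
\begin{equation}\label{fourier}
f(n)=\int_{\mathbb R^r}\widehat\Psi(v)g_v(n)\,dv,\qquad \widehat\Psi(v)\ll(1+|v|)^{-J},
\end{equation}
where $\sum g_v(n)n^{-s}=\prod_j\zeta(s+iv_j/L)^{\kappa_j}$. The function $g_v$ is multiplicative, $|g_v|\le d_{2r}$, and $g_v(p)=\kappa+O(\min(1,|v|\log p/L))$. By Mertens' theorem,
\begin{equation}\label{mertens}
\sum_{p\le T}\frac{|g_v(p)-\kappa|}p\ll\log(2+|v|),
\end{equation}
with a constant depending only on $r$. Before inserting \eqref{fourier} we restrict all sums to integers with no prime factor above $T$. This changes nothing, and makes the sums absolutely convergent.

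For (i), Minkowski's inequality and \eqref{mertens} give
$$
\Big(\sum_n\frac{|f(n)|^2}n\Big)^{1/2}\le\int|\widehat\Psi(v)|\prod_{p\le T}\Big(1+\frac{|g_v(p)|^2}p+O(p^{-2})\Big)^{1/2}dv\ll L^{|k|^2/2},
$$
and we apply \eqref{MV}.

For (ii), take $\varpi\ge0$ with $\varpi=1$ on $[\frac14,4]$. The integral \eqref{four} is holomorphic in the $\alpha_j$. By the maximum principle it is enough to bound it when $|\alpha_j|=3^j/L$. Then $Z\ll L^4$, and the integral over $t$ in each main term is $O(T)$. For $p\le T$ the denominator of $h(p^e)$ is the Euler factor of $Z$, which is $1+O(1/p)$ and bounded away from $0$. So
$$
h(p)=2+O\Big(\frac{\log p}L+\frac1p\Big),\qquad h(p^e)\ll(e+1)p^{81e/L},
$$
and likewise for $h'$. By \eqref{fourier}, the sum over $m,n$ is the integral of $\widehat\Psi(v)\overline{\widehat\Psi(v')}$ against
$$
\prod_{p\le T}\Big(1+\frac{g_v(p)\overline{g_{v'}(p)}+g_v(p)h(p)+\overline{g_{v'}(p)}h'(p)}p+O(p^{-2})\Big).
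$$
Since $|k-2|^2+4\Re(k-2)=|k|^2-4$, this product is $\ll L^{|k|^2-4}(2+|v|+|v'|)^{O_r(1)}$ by \eqref{mertens}. This proves (ii). \hfill$\square$

\medskip
The next inequality will show that our test function is non-negative.

\head{Lemma 3.} {\it If $0<q\le r\le1$ and $a^2+b^2=1$, then}
$$
\frac\pi2(1-a)\frac{r^2}q+a\arcsin q\ge b\arcsin r .
$$

\head{Proof.} Let $P=\pi r^2/(2q)$ and $Q=\arcsin q$. We need $a(P-Q)+b\arcsin r\le P$. By Cauchy's inequality it suffices that
$$
Q^2+\arcsin^2r\le2PQ=\pi r^2Q/q .
$$
The function $\arcsin^2r$ is a power series in $r^2$ with positive coefficients, hence convex in $r^2$. So we need only check $r=q$ and $r=1$. The first case is $Q\le\frac\pi2q$. The second is $Q^2+\pi^2/4\le\pi Q/\sin Q$. If $Q\le2/\pi$, the left side is less than $3$ and the right side is at least $\pi$. If $Q\ge2/\pi$, we use $1/\sin Q\ge1+\frac12(\frac\pi2-Q)^2$ to get
$$
\pi Q/\sin Q\ge\pi Q+(\tfrac\pi2-Q)^2=Q^2+\pi^2/4.\eqno\square
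$$

\section{Estimation of $\mathcal B(A)$}

The intervals $(0.7/q,\,(1-2\delta)/q)$, for integers $3\le q\le1/\delta$, cover $[\delta,\frac13-\delta]$. Choose smooth $\psi_q\ge0$ supported in these intervals, whose sum is at most $1$ and equals $1$ on $[\delta,\frac13-\delta]$. Let $E_{j,q}$ be obtained from $E_j$ by multiplying the $n$-th coefficient by $\psi_q(\log n/L)$. Each $E_{j,q}$ is a polynomial of type $0$. As $E_2$ and $E_3$ have length at most $T^{8\delta}$,
\begin{equation}\label{split}
E_1=\sum_qE_{1,q}+E^*,\qquad E_2=\sum_qE_{2,q},\qquad E_3=\sum_qE_{3,q}.
\end{equation}
The first equation defines $E^*$. Its coefficients are $O(d_2(n))$ and vanish for $n\le X=T^{1/3-\delta}$.

\head{Lemma 4.} {\it Let $-2\le x\le L+1$, $|y|\le2RL$, $B\ge0$, and put $\mathcal T=TL^{|k|^2}(2+|z|+B)^C$. Then}
\begin{align}
\int_T^{2T}|E_{j,q}(s(z))|^{2q}W_B(t)\,dt&\ll\mathcal Te^{-1.4x},\label{m1}\\
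\int_T^{2T}|E^*(s(z))|^4W_B(t)\,dt&\ll\mathcal Te^{-(4/3-9\delta)x}\qquad(x\ge0),\label{m2}\\
\int_T^{2T}|\zeta(s(z))M(s(z))|^4W_B(t)\,dt&\ll\mathcal T.\label{m3}
\end{align}

\head{Proof.} By the support of $\psi_q$,
\begin{equation}\label{pieces}
\|E_{j,q}(\cdot+z/L)\|\ll(2+|z|)^Ce^{-0.7x/q}.
\end{equation}
The polynomial $E_{j,q}(s+z/L)^qD_k(s+B/L)$ has length at most $T$ and type $k$. So \eqref{m1} follows from \eqref{norm} and Lemma 2(i).

For \eqref{m2}, fix $w=B-z$ and define, for $\frac12\le\sigma\le2$,
$$
\mathcal J(\sigma)=\int_{T/2}^{3T}\int_{\mathbb R}\Big|E^*(s)^2D_k(s+w/L)\Big(\frac{s-1}{s+1}\Big)^2e^{(s-iu)^2}\Big|^2dt\,du .
$$
The function inside the modulus is holomorphic in the strip and decays rapidly. The inner integral is therefore a logarithmically convex function of $\sigma$ (see [21, \S7.8]), and by H\"older's inequality so is $\mathcal J$. The weight $\int_{T/2}^{3T}e^{-2(t-u)^2}du$ is bounded, is $\gg1$ on $[T/2,3T]$, and makes the range $t\notin[T/4,4T]$ negligible. In particular the left side of \eqref{m2} is $\ll\mathcal J(\frac12+x/L)$.

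On $\sigma=\frac12$ we use $|E^*|^4\ll|\zeta M|^4+1+\sum_q|E_{1,q}|^4$. We apply Lemma 2(ii) to $M(s)^2D_k(s+w/L)$, and Lemma 2(i) to $D_k(s+w/L)$ and $E_{1,q}(s)^2D_k(s+w/L)$. With \eqref{norm} this gives $\mathcal J(\frac12)\ll\mathcal Te^{4\delta x}$.

On $\sigma=2$ we have $\Re(s+w/L)\ge1-1/L$, so $D_k(s+w/L)\ll L^2$. Since $X^2\le T$, \eqref{MV} gives
$$
\mathcal J(2)\ll L^4\sum_{n>X^2}\frac{(T+n)d_4(n)^2}{n^4}\ll TX^{-6}L^C .
$$
By convexity,
$$
\mathcal J(\tfrac12+x/L)\ll\mathcal Te^{4\delta x}(X^{-6}L^C)^{2x/(3L)}\ll\mathcal Te^{-(4/3-9\delta)x}.
$$

For $x\ge0$, \eqref{m3} follows from \eqref{split}, \eqref{m2}, \eqref{pieces} and Lemma 2(i). For $-2\le x\le0$ it follows from Lemma 2(ii), after translating $t$ by $y/L$. \hfill$\square$

\head{Lemma 5.} {\it The set $\mathcal B(A)$ is empty if $L\le A\le L+1$. For $3\le A\le L$ and $0\le B\le4A$,}
\begin{equation}\label{bad}
\int_{\mathcal B(A)}W_B(t)\,dt\ll TL^{|k|^2}e^{-(4/3-\eps)A}.
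\end{equation}

\head{Proof.} If $x\ge L$, then
$$
E_j(s(z))\ll T^{\delta(3/4-x/L)}\sum_nd_8(n)n^{-5/4}\ll e^{-\delta x/4},
$$
so the inequality in \eqref{G1} holds there for every $t$. If $A\ge L$, then \eqref{G2} follows from $\zeta\ll T^{1/4+\delta}$ and $M\ll T^{2\delta}$. Also \eqref{G3} follows from $|M(s(z))|\le T^{2\delta}e^{2R\delta A}$ and $H(s_A)\ll1$. This proves the first assertion.

Now let $A\le L$. We use repeatedly that $|F(z_0)|^p$ is at most the mean of $|F|^p$ on the disc $|z-z_0|\le1$, when $F$ is holomorphic.

If \eqref{G1} fails, one of the pieces $F$ in \eqref{split} exceeds $\delta e^{-\delta^2x}$ in modulus at a point with $A\le x\le L$ and $|y|\le RA$. Hence
$$
1\ll\int_{A-1}^{L+1}\int_{-RA-1}^{RA+1}|F(s(z))|^pe^{p\delta^2x}\,dy\,dx,
$$
where we take $p=2q$ for $F=E_{j,q}$ and $p=4$ for $F=E^*$. Multiply by $W_B(t)$, integrate over $t$, and use \eqref{m1} and \eqref{m2}. Both $1.4-2q\delta^2$ and $\frac43-9\delta-4\delta^2$ exceed $\frac43-10\delta$, so these $t$ satisfy the bound \eqref{bad}.

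In the same way, by \eqref{m3}, the $t$ for which \eqref{G2} fails contribute $\ll TL^{|k|^2}A^Ce^{-4A/3}$.

Finally let $q=1/(10\delta)$. For $|x|,|y|\le RA+1$, the polynomial
$$
\big(M(s+z/L)H(s+2A/L)\big)^qD_k(s+B/L)
$$
has length at most $T^{4/5+2\delta}$, type $k$, and norm $\ll A^Ce^{2qR\delta A}$. By Lemma 2(i), the $t$ for which \eqref{G3} fails contribute $\ll TL^{|k|^2}A^Ce^{-2qR\delta A}$. This is acceptable because $2qR\delta=R/5\ge2$. \hfill$\square$

\section{Estimation of $\log\zeta$ at good points}

We first prove a statement about analytic functions.

\head{Lemma 6.} {\it For every $\eps>0$ there are $R\ge10$ and $\eta>0$ with the following property. Let $A>0$, and let $f,g$ be holomorphic on the square $|x|,|y|\le R$. Suppose that $f$ is real on the imaginary axis and has no zero on $[0,1]$, that $g(2)=1$, and that in the square
\begin{align}
\log|g|&\le\eta A,\label{h1}\\
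\log|fg|&\le(\tfrac13+\tfrac x2+\eta)A\qquad(x\ge0),\label{h2}\\
\big|\log|fg|-\tfrac x2A\big|&\le\eta A\qquad(x\ge1).\label{h3}
\end{align}
Then, with the logarithm continued along $[0,2]$, we have for $|\vartheta|\le\frac\pi2$}
$$
\Re\Big(e^{i\vartheta}\big(\log f(0)-\log f(2)+A\big)\Big)\le\Big(\frac{\sqrt2}3+\eps\Big)A .
$$

\head{Proof.} Write $e^{i\vartheta}=a+ib$, so $a\ge0$. Replacing $f,g$ by $\overline{f(\bar z)},\overline{g(\bar z)}$ if necessary, we may suppose that $b\ge0$. Put
$$
U(z)=A^{-1}\log|f(z)|,\qquad \theta(x)=A^{-1}(\arg f(x)-\arg f(2))\quad(0\le x\le2).
$$
Take any sequence of admissible data with $R\to\infty$ and $\eta\to0$, and let $o(1)$ refer to this sequence. Since $U(2)=1+o(1)$, it suffices to prove
\begin{equation}\label{goal}
aU(0)-b\theta(0)\le\frac{\sqrt2}3+o(1).
\end{equation}

{\it Step 1. The function $U$.} It is subharmonic, and even in $x$ by reflection. The function $A^{-1}\log|g|$ is subharmonic, at most $\eta$, and zero at $2$. By the mean value inequality on discs centred at $2$, it tends to $0$ in $L^1$ on compact sets. Now use \eqref{h2}, evenness, and the mean value inequality for $U$ on small discs. We get, uniformly on compact sets,
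\begin{equation}\label{U1}
U(z)\le\tfrac13+\tfrac12|x|+o(1).
\end{equation}
By \eqref{h3}, $U$ is harmonic for $|x|>1$ and tends to $|x|/2$ there in $L^1$ on compact sets. Hence
\begin{equation}\label{U2}
U(z)=\tfrac12|x|+o(1)\quad(|x|>1),\qquad \theta(x)=o(1)\quad(1<x\le2),
\end{equation}
locally uniformly. From \eqref{U1}, \eqref{U2} and the mean value inequality, for each fixed real $y_0$,
\begin{equation}\label{U3}
\iint_{|z-2-iy_0|\le5}|U|\,dx\,dy\le C_0+o(1),
\end{equation}
where $C_0$ is absolute.

{\it Step 2. The test function.} Fix $1<\lambda<2$ and define $w=u+iv$ by
$$
\sin w=\frac3{\sqrt8}\tanh\frac{\pi(y-ix)}{2\lambda}.
$$
Let $\Gamma$ be the union of the two slits $x=0$, $|\tanh(\pi y/2\lambda)|\ge\sqrt8/3$. Then $z\mapsto w$ maps the strip $|x|<\lambda$, with $\Gamma$ removed, conformally onto the strip $|u|<\frac\pi2$. It fixes $0$, and $u$ has the sign of $y$. With $c=\frac\pi2(1-a)$, put
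$$
\Phi(z)=a\log|\cot\tfrac w2|+c\,\Re\cos w+b\big(u-\tfrac\pi2\sgn y\big).
$$
This function is even in $x$ and extends continuously by $0$ to $\Gamma$.

We claim that $\Phi\ge0$. With $r=\cos u$ and $q=\cos u/\cosh v$ we have
$$
\log|\cot\tfrac w2|=\operatorname{artanh}q\ge\arcsin q,\qquad\Re\cos w=r^2/q .
$$
For $y<0$ all three terms of $\Phi$ are non-negative. For $y>0$ the last term is $-b\arcsin r$, and Lemma 3 applies.

Near a point of $\Gamma$, the function $\Phi$ is non-negative, zero on $\Gamma$ and harmonic off $\Gamma$. It is therefore subharmonic there. So, as distributions on $|x|<\lambda$,
\begin{equation}\label{lap}
\Delta\Phi=2\pi\mu-2\pi a\,\delta_0(z)-\pi b\,\delta_0'(y),
\end{equation}
where $\mu$ is a positive measure on $\Gamma$ and $\delta_0$ is the Dirac mass.

Let $y\to\pm\infty$ with $0<x<\lambda$. Then $w=\pm\frac\pi2-iv_0+O(e^{-\pi|y|/\lambda})$, where $\sinh v_0=1/\sqrt8$. Since the arcsine continues analytically through $\pm3/\sqrt8$ from either side, $\Phi$ and its first two derivatives off $\Gamma$ are $O(e^{-|y|})$ for large $|y|$.

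{\it Step 3. The integrals of $\Phi$.} The last term of $\Phi$ is odd in $y$, and the other two are harmonic for $0<x<\lambda$. Therefore
\begin{equation}\label{lin}
\int_{\mathbb R}\Phi(x+iy)\,dy=p_0+p_1|x|
\end{equation}
for some constants $p_0,p_1$. By the Cauchy--Riemann equations, a term $\Re G$ with $G$ holomorphic contributes to $p_1$ the total change of $\Im G$ along a vertical line in $x>0$. On such a line $v<0$.

For $G=\cos w$ we have $\Im G=-\sin u\sinh v$, so the change is $2\sinh v_0=1/\sqrt2$. The substitution $\xi=\tanh(\pi y/2\lambda)$ shows that the integral of $\Re G$ on $x=0$ is
$$
\frac{2\lambda}\pi\int_{-\sqrt8/3}^{\sqrt8/3}\frac{\sqrt{1-9\xi^2/8}}{1-\xi^2}\,d\xi=\sqrt2\,\lambda .
$$
For $G=\log\cot\frac w2$ we have $\Im G=\arg(\sin u-i\sinh v)\in(0,\pi)$, so the change is $-\gamma$, where $\gamma=\pi-2\arcsin\frac13$. Here $\Re G$ tends to $0$ as $x\to\lambda$, and it is dominated by the Green function of the strip with pole at $0$. So its integral is $\gamma(\lambda-|x|)$. Thus
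\begin{equation}\label{pp}
p_0=\lambda(a\gamma+\sqrt2\,c),\qquad p_1=-a\gamma+c/\sqrt2 .
\end{equation}

Let $\omega(z)=\omega_1(x)\omega_2(y)$, with smooth even factors taking values in $[0,1]$. We take $\omega_1=1$ near $[-1,1]$, with support in $(-\lambda,\lambda)$. For large $Y$ we take $\omega_2=1$ on $[-Y,Y]$, with support in $[-Y-1,Y+1]$ and derivatives bounded independently of $Y$. Testing \eqref{lap} against $\omega$, using \eqref{lin} and letting $Y\to\infty$, we find
\begin{equation}\label{mass}
\mu(\Gamma)=a+p_1/\pi .
\end{equation}

{\it Step 4. The sum over the zeros.} We have $\Delta U=2\pi A^{-1}\sum_\rho\delta_\rho$, where $\rho$ runs over the zeros of $f$. Since $\omega\Phi\ge0$, \eqref{lap} gives
\begin{align}
0\le\frac1A\sum_\rho(\omega\Phi)(\rho)={}&\int\omega U\,d\mu-aU(0)+\frac b2\int\omega_1(x)\,\partial_yU(x)\,dx\nonumber\\
&+\frac1{2\pi}\iint U\,(2\nabla\omega\cdot\nabla\Phi+\Phi\Delta\omega)\,dx\,dy .\label{green}
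\end{align}
To justify this, apply it to radial smoothings of $U$. They decrease to $U$, and they eventually agree with $U$ near the segment $[-\lambda,\lambda]$, on which $f$ has no zero.

By \eqref{U1}, the first integral is at most $\frac13\mu(\Gamma)+o(1)$. On the real axis $\partial_yU$ is even, and equals $-\theta'(x)$ for $x\ge0$. So by \eqref{U2} the third term is
$$
b\theta(0)+b\int_0^\lambda\omega_1'(x)\theta(x)\,dx=b\theta(0)+o(1).
$$
In the last term, the part containing derivatives of $\omega_2$ is $O(e^{-Y})+o(1)$ by \eqref{U3}. The other part is supported in $|x|>1$. By \eqref{U2} and \eqref{lin} it equals
$$
\frac1{2\pi}\int_0^\lambda x\big(\omega_1(x)(p_0+p_1x)\big)''dx+O_\lambda(e^{-Y})+o(1)=\frac{p_0}{2\pi}+O_\lambda(e^{-Y})+o(1).
$$
Inserting these estimates and \eqref{mass} into \eqref{green}, we obtain
$$
aU(0)-b\theta(0)\le\frac a3+\frac{p_1}{3\pi}+\frac{p_0}{2\pi}+O_\lambda(e^{-Y})+o(1),
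$$
uniformly in $a,b$. By \eqref{pp}, the first three terms on the right add up to
$$
a\Big(\frac13+\frac\gamma{6\pi}\Big)+(1-a)\frac{\sqrt2}3+O(\lambda-1).
$$
As $\gamma<\pi-\frac23$, we have $\frac13+\frac\gamma{6\pi}<0.465<\frac{\sqrt2}3$. Taking $\lambda$ close to $1$ and then $Y$ large, we get \eqref{goal}. \hfill$\square$

\head{Lemma 7.} {\it There is an integer $A_0=A_0(\eps)\ge3$ such that, if $A_0\le A\le L+1$ and $t$ is $A$-good and not an ordinate, then
\begin{equation}\label{approx}
|\zeta(s_A)^k|^2\asymp W_{2A}(t),
\end{equation}
and for $|\vartheta|\le\frac\pi2$}
\begin{equation}\label{return}
\Re\Big(e^{i\vartheta}\big(\log\zeta(\tfrac12+it)-\log\zeta(s_A)\big)\Big)\le\Big(\frac{\sqrt2}3+\eps\Big)A+O(1).
\end{equation}

\head{Proof.} For $A_0$ large, \eqref{G1} gives $|E_j|\le\frac12$ in the half-strip $x\ge A$, $|y|\le RA$. So $\zeta$, $M$ and $D_k$ have no zero there, and we take their logarithms to vanish at $x=+\infty$. By \eqref{E},
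$$
\log\zeta+\log M=\log(1+E_1)\ll1,\qquad \frac d{ds}(\log D_k+k\log M)=\frac{LE_3}{1+E_2}\ll Le^{-\delta^2x}.
$$
Integrating the second relation from $s_A$ to $+\infty$ gives $k\log\zeta(s_A)=\log D_k(s_A)+O(1)$. This is \eqref{approx}.

For \eqref{return} we apply Lemma 6 to
$$
f(z)=\frac{\chi(s(Az))^{-1/2}\zeta(s(Az))}{|\zeta(s_A)|},\qquad g(z)=\frac{M(s(Az))}{M(s_A)}.
$$
By the functional equation, $f$ is real on the imaginary axis. Stirling's formula gives $\chi'/\chi=-L+O(1)$ in the region considered, whence
\begin{equation}\label{stir}
\log\chi(s(Az))^{-1/2}-\log\chi(s(0))^{-1/2}=\tfrac12Az+O(1).
\end{equation}
Also $|\chi(s(0))|=1$, and the moduli of $\zeta(s_A)M(s_A)$ and $M(s_A)H(s_A)$ lie in $[\frac12,\frac32]$. For $A_0$ large, \eqref{h1} now follows from \eqref{G3} and $4R\delta\le\eta$, while \eqref{h2} and \eqref{h3} follow from \eqref{G1} and \eqref{G2}. Finally, by \eqref{stir},
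$$
\log f(0)-\log f(2)+A=\log\zeta(\tfrac12+it)-\log\zeta(s_A)+O(1).\eqno\square
$$

\section{Proof of Theorem 1}

Let $A(t)$ be the least integer $A\ge A_0$ for which $t$ is $A$-good. By Lemma 5 it exists and is at most $L+1$. If $A(t)=A>A_0$, then $t\in\mathcal B(A-1)$, and we may use \eqref{bad} with $B=2A$. For $A=A_0$ we use Lemma 2(i) instead. Together with Lemma 7 this gives

\head{Theorem 2.} {\it Let $0<\eps<\frac1{10}$ and $|k|\le2$. There is a measurable function $A(t)$ on $[T,2T]$, with positive integer values, such that the point $s^*=\frac12+2A(t)/L+it$ has the following properties. For almost all $t$ and all $|\vartheta|\le\frac\pi2$,
$$
\Re\Big(e^{i\vartheta}\big(\log\zeta(\tfrac12+it)-\log\zeta(s^*)\big)\Big)\le\Big(\frac{\sqrt2}3+\eps\Big)A(t)+O_\eps(1),
$$
and for every $A\ge1$,}
$$
\int_{A(t)=A}|\zeta(s^*)^k|^2dt\ll_\eps TL^{|k|^2}e^{-(4/3-\eps)A}.
$$

\head{Proof of Theorem 1.} As $K<\sqrt2$, we can choose $\eps$ with $2K(\frac{\sqrt2}3+\eps)<\frac43-\eps$. Theorem 2 with $\vartheta=\arg k$ gives
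$$
I_k(T)\ll TL^{|k|^2}\sum_{A\ge1}\exp\Big(2K\Big(\frac{\sqrt2}3+\eps\Big)A-\Big(\frac43-\eps\Big)A\Big)\ll TL^{|k|^2}.
$$

We turn to the lower bound. By \eqref{MV},
$$
\int_T^{2T-1}W_{2A}(t)\,dt\gg Te^{-4\delta A}\sum_{n\le T^\delta}\frac{|d_k(n)|^2}n\gg TL^{|k|^2}e^{-4\delta A},
$$
with constants independent of $A$. Comparing this with \eqref{bad}, we can fix $A=A(\eps)\ge A_0$ so that the set $\mathcal G$ of $A$-good points of $[T,2T-1]$ satisfies
\begin{equation}\label{low}
\int_{\mathcal G}W_{2A}(t)\,dt\gg TL^{|k|^2}.
\end{equation}

Let $t\in\mathcal G$. By \eqref{G1}--\eqref{G3}, the functions
$$
h_1(z)=\frac{\zeta(s(z))M(s(z))}{\zeta(s_A)M(s_A)},\qquad h_2(z)=\frac{M(s(z))}{M(s_A)}
$$
are $O(1)$ on the fixed rectangle $-1<x<3A$, $|y|<2$, and equal $1$ at $z=2A$. Map this rectangle conformally to a disc, with $2A$ going to the centre. Jensen's formula and the Borel--Carath\'eodory inequality then show that, on any fixed compact subrectangle, $h_j$ is a product of $O(1)$ factors $z-\rho$, with $\rho$ in the rectangle, and the exponential of a bounded holomorphic function. Hence $\int_0^1|\log h_j(iy)|\,dy\ll1$, where the logarithm is continued from $2A$ through $2A+iy$ to $iy$.

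Since $\zeta$ has no zero for $x\ge A$, $|y|\le1$, these branches satisfy
$$\log h_1(iy)-\log h_2(iy)=\log\zeta(s(iy))-\log\zeta(s_A).$$
By Jensen's inequality and \eqref{approx},
$$
\int_0^1|\zeta(\tfrac12+it+iy/L)^k|^2dy\gg|\zeta(s_A)^k|^2\gg W_{2A}(t).
$$
Integrating over $t\in\mathcal G$ and using \eqref{low}, we get $I_k(T)\gg TL^{|k|^2}$. \hfill$\square$

\medskip
For $\log|\zeta|$, large deviation bounds on the scale $\log\log T$ follow from [8], and sharp ones were proved by Arguin and Bailey [1]. For the argument we now have

\head{Corollary 1.} {\it Let $K<\sqrt2$. Uniformly for $0\le V\le K\log\log T$,}
$$
\operatorname{meas}\{t\in[T,2T]:\pi|S(t)|\ge V\}\ll_KT\exp\Big(-\frac{V^2}{\log\log T}\Big).
$$

\head{Proof.} Use Theorem 1 with $k=\pm iV/\log\log T$, and Markov's inequality. \hfill$\square$

\medskip
Exponential decay of the proportion of zeros of high multiplicity is known with a small constant in the exponent; see Korolev [15] and the work of Fujii cited there. Our estimates give every constant below $\sqrt2\,\pi=4.44\ldots$

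\head{Corollary 2.} {\it Let $c<\sqrt2\,\pi$. Uniformly for $m\ge1$, the number of zeros with ordinate in $(0,T]$ and multiplicity at least $m$, counted with multiplicity, is $O_c(e^{-cm}N(T))$.}

\head{Proof.} Take $k=0$, so that $W_B=1$. For $t\in[T,2T-1]$ let $t'=t+1/L$ and $n(t)=N(t')-N(t)$. Suppose that $t$ and $t'$ are both $A$-good, with $A\ge A_0$, and are not ordinates.

The function $g$ in the proof of Lemma 7 has no zero in $|z-2|<1$ and satisfies \eqref{h1}. By the Borel--Carath\'eodory inequality, $\log g(2+i/A)\ll1$. Since $\log\zeta+\log M\ll1$ for $x\ge A$, it follows that $\log\zeta(s_A+i/L)-\log\zeta(s_A)\ll1$. Now apply \eqref{return} at $t$ and $t'$ with $\vartheta=\pm\frac\pi2$. By \eqref{N},
$$
\pi n(t)\le2\Big(\frac{\sqrt2}3+\eps\Big)A+C_1,\qquad C_1=C_1(\eps).
$$
For large $m$, let $A\le L+1$ be the largest integer for which the right side is less than $\pi m$. Then, outside a null set, $n(t)\ge m$ forces $t$ or $t'$ into $\mathcal B(A)$. Fix $c'\in(c,\sqrt2\,\pi)$ and take $\eps$ small. Since $\frac43\pi\big/\frac{2\sqrt2}3=\sqrt2\,\pi$, Lemma 5 gives
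$$
\operatorname{meas}\{t\in[T,2T-1]:n(t)\ge m\}\ll Te^{-c'm},
$$
and this is trivial for bounded $m$. So the number of zeros of multiplicity at least $m$ with ordinate in $[T+1,2T-1]$ is at most
$$
L\int_{n(t)\ge m}n(t)\,dt\ll TLe^{-cm}.
$$
We sum this over a geometric sequence of values of $T$. The finitely many zeros that remain are absorbed in the implied constant. \hfill$\square$

\section*{References}

\begin{itemize}
\item[{[1]}] L.-P. Arguin and E. Bailey, {\sl Large deviation estimates of Selberg's central limit theorem and applications}, arXiv:2202.06799.
\item[{[2]}] S. Bettin, H. M. Bui, X. Li and M. Radziwi\l\l, {\sl A quadratic divisor problem and moments of the Riemann zeta-function}, J. Eur. Math. Soc. {\bf 22} (2020), 3953--3980.
\item[{[3]}] S. Bettin, V. Chandee and M. Radziwi\l\l, {\sl The mean square of the product of the Riemann zeta function with Dirichlet polynomials}, J. reine angew. Math. {\bf 729} (2017), 51--79.
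\item[{[4]}] E. Carneiro, V. Chandee and M. B. Milinovich, {\sl Bounding $S(t)$ and $S_1(t)$ on the Riemann hypothesis}, Math. Ann. {\bf 356} (2013), 939--968.
\item[{[5]}] V. Chandee and K. Soundararajan, {\sl Bounding $|\zeta(\frac12+it)|$ on the Riemann hypothesis}, Bull. London Math. Soc. {\bf 43} (2011), 243--250.
\item[{[6]}] D. A. Goldston and S. M. Gonek, {\sl A note on $S(t)$ and the zeros of the Riemann zeta-function}, Bull. London Math. Soc. {\bf 39} (2007), 482--486.
\item[{[7]}] A. J. Harper, {\sl Sharp conditional bounds for moments of the Riemann zeta function}, arXiv:1305.4618.
\item[{[8]}] W. Heap, M. Radziwi\l\l\ and K. Soundararajan, {\sl Sharp upper bounds for fractional moments of the Riemann zeta function}, Quart. J. Math. {\bf 70} (2019), 1387--1396.
\item[{[9]}] W. Heap and K. Soundararajan, {\sl Lower bounds for moments of zeta and $L$-functions revisited}, Mathematika {\bf 68} (2022), 1--14.
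\item[{[10]}] D. R. Heath-Brown, {\sl Fractional moments of the Riemann zeta-function}, J. London Math. Soc. (2) {\bf 24} (1981), 65--78.
\item[{[11]}] C. P. Hughes and M. P. Young, {\sl The twisted fourth moment of the Riemann zeta function}, J. reine angew. Math. {\bf 641} (2010), 203--236.
\item[{[12]}] A. E. Ingham, {\sl On the estimation of $N(\sigma,T)$}, Quart. J. Math. {\bf 11} (1940), 291--292.
\item[{[13]}] S. Inoue, {\sl Exponential moments of the logarithm of the Riemann zeta-function twisted by arguments}, arXiv:2208.11442.
\item[{[14]}] J. P. Keating and N. C. Snaith, {\sl Random matrix theory and $\zeta(1/2+it)$}, Comm. Math. Phys. {\bf 214} (2000), 57--89.
\item[{[15]}] M. A. Korolev, {\sl On multiple zeros of the Riemann zeta function}, Izv. Math. {\bf 70} (2006), 427--446.
\item[{[16]}] H. L. Montgomery and R. C. Vaughan, {\sl Hilbert's inequality}, J. London Math. Soc. (2) {\bf 8} (1974), 73--82.
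\item[{[17]}] J. Najnudel, {\sl Exponential moments of the argument of the Riemann zeta function on the critical line}, arXiv:1804.00343.
\item[{[18]}] M. Radziwi\l\l\ and K. Soundararajan, {\sl Continuous lower bounds for moments of zeta and $L$-functions}, Mathematika {\bf 59} (2013), 119--128.
\item[{[19]}] A. Selberg, {\sl Contributions to the theory of the Riemann zeta-function}, Arch. Math. Naturvid. {\bf 48} (1946), 89--155.
\item[{[20]}] K. Soundararajan, {\sl Moments of the Riemann zeta function}, Ann. of Math. {\bf 170} (2009), 981--993.
\item[{[21]}] E. C. Titchmarsh, {\sl The Theory of the Riemann Zeta-Function}, second edition, revised by D. R. Heath-Brown, Oxford University Press, 1986.
\end{itemize}

\end{document}
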